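# Transonic flow past an arbitrary profile: the Morawetz problem with subsonic free stream

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that steady planar potential flow of a polytropic gas, $1<\gamma<3$, past any smooth profile has an admissible weak solution for every free-stream Mach number in $(0,1)$. The solution satisfies the exact slip condition, has only compressive shocks, and is smooth and subsonic outside a bounded set. No assumption is made on stagnation, cavitation or the flow angle.

## 1. Introduction

Let $\mathcal O\subset\mathbb R^2$ be the interior of a smooth Jordan curve, and let $\Omega=\mathbb R^2\setminus\overline{\mathcal O}$. Steady irrotational flow past $\mathcal O$ has velocity $u=\nabla\phi$ and speed $q=|u|$, and satisfies
$$\operatorname{div}(\rho(q)u)=0\ \text{ in }\Omega,\qquad \rho u\cdot n=0\ \text{ on }\partial\Omega,\qquad u\to u_\infty=(q_\infty,0)\ \text{ at infinity}.\tag{1.1}$$
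In suitable units the density and the Mach number are
$$\rho=(1-q^2)^\beta,\qquad M^2=-\frac q\rho\frac{d\rho}{dq}=\frac{2\beta q^2}{1-q^2},\qquad \beta=\frac1{\gamma-1}.$$
Stagnation is $q=0$, the sonic speed is $q_c=(1+2\beta)^{-1/2}$, and vacuum is $q=1$. The equation is elliptic for $q<q_c$ and hyperbolic for $q>q_c$.

### Previous results

Shiffman [16] and Bers [3] constructed subsonic flows for $q_\infty$ below a critical speed $\hat q$ depending on the profile. Chen, Dafermos, Slemrod and Wang [5] reached $q_\infty=\hat q$. The extensions to rotational flow, most recently by Wang, Wang and Wang [18] for axisymmetric obstacles, stop at the corresponding threshold. This paper concerns what lies beyond it.

Morawetz showed that shock-free transonic flows are exceptional [13], and proposed to construct weak solutions by compensated compactness [14]. This is the *Morawetz problem*; see the survey [4]. The best previous results are the following.

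* Morawetz [14] proved convergence of approximate solutions under the assumptions that they stay uniformly away from stagnation and vacuum, have uniformly bounded flow angle, and have compact entropy production.
* Gamba and Morawetz [11] constructed viscous approximations with uniformly bounded speed in a bounded domain.
* Chen, Slemrod and Wang [7] gave a viscous approximation that stays away from vacuum for $1\le\gamma<3$. The bounds on stagnation and on the angle remain assumptions, and the slip condition is obtained only as an inequality.
* Chen, Giron and Schulz [6] proved an unconditional theorem for $\gamma=3$ and a supersonic free stream. Their flows are supersonic everywhere, and the slip condition is again an inequality.

See [10] for another conditional approach. To my knowledge, no existence theorem for general profiles was known when $\hat q<q_\infty<q_c$.

### The result

Write $u=q(\cos\theta,\sin\theta)$ and $u^\perp=(-u_2,u_1)$. The entropy used to select admissible solutions in [6, 7, 15] is
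$$Q_*=(\rho\sigma-1)u+\theta u^\perp,\qquad \sigma(q)=\int_{q_c}^q\frac{ds}{s\rho(s)}.$$
A point is a *jump point* of $u$ if the blow-ups of $u$ there converge in $L^1_{\rm loc}$ to distinct constants $u^\pm$ on two half-planes $\pm x\cdot n>0$.

**Theorem 1.** *Let $1<\gamma<3$ and $0<q_\infty<q_c$. There is a Lipschitz function $\phi$ on $\Omega$ such that $u=\nabla\phi$ satisfies $|u|\le1$ and has the following properties.*

1. *(Equation and slip condition.) $\int_\Omega\rho(q)u\cdot\nabla\eta\,dx=0$ for all $\eta\in C_c^\infty(\mathbb R^2)$.*
2. *(Entropy condition.) At every jump point, $(u^+-u^-)\cdot n<0$. Moreover, $\operatorname{div}Q_*\ge0$ in distributions on every open set where $u$ takes values in a closed sector of opening less than $\pi$.*
3. *(Far field.) Outside a bounded set, $u$ is smooth and subsonic. Also $u(x)\to u_\infty$ as $|x|\to\infty$, and $u-u_\infty\in L^p(\Omega)$ for all $p>2$.*

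*The field $u$ is an almost everywhere limit of solutions of the viscous problem (2.1).*

When gas crosses a jump, the first assertion in (2) says that its density increases. The second assertion is local because $Q_*$ needs a branch of $\theta$. Both follow from the inequality (7.1), which holds throughout $\Omega$.

The flow has zero circulation. We do not claim uniqueness, absence of vacuum, or a globally bounded branch of $\theta$. The theorem is planar and irrotational, so it does not contain the subsonic results of [18].

The proof has three main ingredients.

* We use a viscous Bernoulli law for which the potential and the stream function form a homeomorphism. This bounds the dissipation for topological reasons (§§2–4).
* We reduce Young measures with no restriction on stagnation, vacuum or angle. The commutation relations themselves force all exponential moments of $\log q$ and $\theta$ to be finite (§5).
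* The same mechanism gives a coercive null Lagrangian, which controls the far field (§§6–7).

### Conventions and standard tools

We put $a\times b=a_1b_2-a_2b_1$, extended bilinearly to $\mathbb C^2$. Besides linear elliptic estimates and the Leray–Schauder theorem, we use the following facts.

* **Quasiregular maps** [2]. A nonconstant planar quasiregular map is open and discrete, with positive local degrees. The inverse of a $K$-quasiconformal map is locally Hölder continuous with exponent $1/K$.
* **The div–curl lemma** of Murat and Tartar [17]. Suppose $Y_j\rightharpoonup Y$ and $Y_j'\rightharpoonup Y'$ weakly-$*$ in $L^\infty$, with divergences bounded in $L^1_{\rm loc}$. Then $Y_j\times Y_j'\rightharpoonup Y\times Y'$.

## 2. The viscous problem

Take $R$ so large that $\overline{\mathcal O}\subset B_{R/4}$. Let $\mathbb T=\mathbb R^2/R\mathbb Z^2$ and $\Omega_R=\mathbb T\setminus\overline{\mathcal O}$. For $0<\varepsilon\le1$ consider
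$$\operatorname{div}(h^\beta u)=0,\qquad \varepsilon\Delta\phi=\Lambda:=q^2+h-1,\qquad u\cdot n|_{\partial\mathcal O}=0,\tag{2.1}$$
where $u=\nabla\phi$ and $\phi_{\rm p}=\phi-u_\infty\cdot x$ is periodic. This is a retarded-density model in the spirit of [11, 14]. Write $D=u\cdot\nabla$ for the derivative along trajectories. Constants $C,c$ are independent of $\varepsilon$ and $R$.

**Proposition 2.1.** *Problem (2.1) has a solution with $\phi_{\rm p}\in W^{2,p}$ for all $p<\infty$, and with $h$ and $Dh$ continuous on $\overline{\Omega_R}$. It satisfies*
$$q\le C_0,\qquad 0<h\le1,\qquad h<1\ \text{ where }q\ne0,\qquad Dh=-h\Delta\phi/\beta .$$

*Proof.* Given a continuous $f$ of mean zero, solve $\Delta\phi=f$ with the stated boundary and periodicity conditions. Then $u$ is log-Lipschitz and tangent to the boundary, so it generates a flow $X_s$ on $\overline{\Omega_R}$. If $g$ and $Dg$ are continuous, Liouville's formula gives $\operatorname{div}(gu)=Dg+g\Delta\phi$, with no flux through the boundary.

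Put $\kappa=1/(\beta\varepsilon)$ and define
$$\frac1{h(x)}=\int_0^\infty\kappa\exp\Big(-\kappa\int_0^s(1-q^2)(X_{-r}x)\,dr\Big)ds .$$
Since $D\phi_{\rm p}=u\cdot(u-u_\infty)\ge\frac12(q^2-q_\infty^2)$, the inner integral is at least $(1-q_\infty^2)s-2\operatorname{osc}\phi_{\rm p}$. So $h$ is continuous and positive. The formula also gives $h\le1$, strictly where $q\neq0$, and $Dh=-\kappa h\Lambda$.

Let $\mathcal Tf=(\Lambda-\bar\Lambda)/\varepsilon$, where $\bar\Lambda$ is the mean of $\Lambda$. A bounded set of $f$ gives a precompact set of fields $u$ with a common log-Lipschitz modulus. Uniform convergence of such fields implies convergence of their flows, and hence uniform convergence of $h$. Thus $\mathcal T$ is continuous and compact.

Suppose $f=t\mathcal Tf$ with $0<t\le1$. Then $\operatorname{div}(h^{t\beta}u)=-t\bar\Lambda h^{t\beta}/\varepsilon$, and integration gives $\bar\Lambda=0$. The positive function $v=e^{-t\phi/\varepsilon}$ therefore satisfies
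$$\varepsilon^2\Delta v=t^2(1-h)v,\qquad \partial_nv=0 .$$
Apply the Harnack inequality and the gradient estimate at scale $\varepsilon$, up to the Neumann boundary. They give $\varepsilon|\nabla v|\le C_0v$, that is, $tq\le C_0$.

Hence $|f|\le(C_0q+1)/\varepsilon$. Also $\int q^2\le R^2$, because $\bar\Lambda=0$. Elliptic estimates now bound $\|f\|_\infty$ independently of $t$. The Leray–Schauder theorem gives a fixed point at $t=1$, and it solves (2.1). ∎

## 3. The viscous flow has no interior stagnation point

We use Hopf's secant argument [12] in the following form.

**Lemma 3.1.** *Let a simple regular $C^1$ arc lie in the interior of a convex set, except for its endpoints, where it meets the boundary transversally. Let $T_0,T_1$ be its end tangents and $d$ its chord, viewed as complex numbers. Then its total turning is $\operatorname{Arg}(d/T_0)+\operatorname{Arg}(T_1/d)$, which has absolute value less than $2\pi$.*

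*Proof.* The direction of the secant from parameter $s$ to parameter $s'$ is continuous on the triangle $s\le s'$. On the diagonal it is the tangent direction. On each of the other two sides it stays in a half-plane. ∎

**Proposition 3.2.** *In $\Omega_R$ we have $q>0$, and $\theta$ has a continuous single-valued branch. If $\Gamma\subset\Omega\cap B_{R/2}$ is a smooth Jordan curve with total absolute curvature $\mathcal K$, then*
$$\Big|\int_\Gamma\theta\,d\phi\Big|\le(3\pi+\mathcal K)\int_\Gamma|d\phi|.\tag{3.1}$$

*Proof.* The first step is modelled on the theory of $\sigma$-harmonic maps [1].

*Injectivity.* Lift the solution to the periodically perforated plane $\Omega^\#$. Extended by zero, $h^\beta u$ is divergence free on $\mathbb R^2$. So there is a Lipschitz function $\psi$, constant on each obstacle, with $\nabla\psi=h^\beta u^\perp$ in $\Omega^\#$. Extend $\phi_{\rm p}$ to a periodic Lipschitz function, and put $F=(\phi,\psi)$.

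Then $F(x)=Ax+\text{periodic}$. The number $\det A$ is the mean of the Jacobian $h^\beta q^2\mathbf 1_{\Omega^\#}$, so it is positive. Hence $F$ has degree one.

On $\Omega^\#$ the map $F$ is $C^1$ and quasiregular. If two points of $\Omega^\#$ had the same image, an open set of values would have two preimages. The obstacles are mapped to segments, so one of these values would lie outside their images. The degree there would be at least two. Thus $F$ is injective on $\Omega^\#$.

*No stagnation.* Near $x_0\in\Omega^\#$, the map $(\phi,\psi/h^\beta(x_0))$ is $\frac54$-quasiconformal, because $h$ is continuous. So $|F(x)-F(x_0)|$ is bounded below by a multiple of $|x-x_0|^{5/4}$. If $u(x_0)=0$, then $u\in C^{1/2}$ would give $|F(x)-F(x_0)|=O(|x-x_0|^{3/2})$. Hence $q>0$.

*The angle.* Along a curve with tangent angle $\alpha$, the image under $F$ has tangent
$$q\big(\cos(\alpha-\theta),\,h^\beta\sin(\alpha-\theta)\big).$$
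Its argument differs from $\alpha-\theta$ by less than $\pi/2$.

The map $F$ sends each line $x_i=R/2$ to a simple curve $c$ for which $c(s+R)-c(s)$ is constant. The homotopy $(c(s+r)-c(s))/r$, $0<r\le R$, shows that $c'$ has winding number zero over a period. So does $u$. These two loops generate the fundamental group of $\Omega_R$, so $\theta$ is single-valued.

*The estimate.* For almost every $t$, the set $\Gamma\cap\{\phi>t\}$ is empty, all of $\Gamma$, or a finite union of arcs. The image of each arc satisfies Lemma 3.1 in a half-plane. So $\theta$ changes by at most $3\pi+\mathcal K$ along the arc. By the area formula, $-\int_\Gamma\theta\,d\phi$ is the integral in $t$ of the sum of these changes. The number of arcs integrates to $\frac12\int_\Gamma|d\phi|$. ∎

## 4. Entropies and uniform estimates

Put $\ell=\log q$ and $\zeta=\ell+i\theta$. The physical states with $q>0$ form the half-plane $\mathcal X=\{\ell\le0\}$. For $\mu\in\mathbb C$ consider Chaplygin's system
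$$b'=\mu a,\qquad (a/\rho)'=\mu(1-M^2)b/\rho,\qquad {}'=d/d\ell .\tag{4.1}$$
The second equation is equivalent to $a'=\mu b-M^2(a+\mu b)$. Each solution gives a Loewner–Morawetz entropy $e^{i\mu\theta}(iau+bu^\perp)$.

**Lemma 4.1.** *For $\mu\ne-1,-2,\dots$, system (4.1) has a solution $(a_\mu,b_\mu)=q^\mu(A_\mu,B_\mu)$ with $A_\mu=B_\mu=1$ at $q=0$. The functions $A_\mu,B_\mu$ are jointly analytic in $(\mu,q)$ for $q<1$, and holomorphic in $\mu$ with values in $C[0,1]$. We have $(A_0,B_0)=(\rho,1)$. For each $\alpha<\min(\beta,1)$,*
$$a_\mu+\mu b_\mu=O((1-q^2)^\alpha)\quad\text{as }q\to1 .$$

*Proof.* In the variable $q^2$, the system for $(A,B)$ has a regular singular point at $0$ with exponents $0$ and $-\mu$. The Frobenius series gives the solution for $q<1$.

Near $q=1$ put $y=a+\mu b$. Then
$$b'=\mu y-\mu^2b,\qquad (y/\rho)'=\mu\big((1-\mu^2)b+\mu y\big)/\rho .$$
Since $\rho$ is decreasing, this is a Volterra system for $(b,y)$ with bounded kernel. Its solution is bounded and holomorphic in $\mu$, and $|y|\le C\rho\,(1+\int^\ell\rho^{-1})$. This gives the last assertion. ∎

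Define
$$Q_\mu(\zeta)=e^{\mu\zeta}H_\mu,\qquad H_\mu=iA_\mu u+B_\mu u^\perp .$$
In particular $Q_0=i\rho u+u^\perp$. We have
$$\tfrac1{2i}\,Q_\mu\times\overline{Q_\mu}=q^2|e^{\mu\zeta}|^2J_\mu(q),\qquad J_\mu=\operatorname{Re}(A_\mu\overline{B_\mu}).$$

**Lemma 4.2.** *For each $\mu_*\in i\mathbb R$ there are a rational $t>0$ and $\delta,c>0$ such that, for all $\mu$ near $\mu_*$,*
$$J_\mu-\delta q^{2t}J_{\mu+t}\ge c\quad\text{on }[0,1].\tag{4.2}$$

*Proof.* For imaginary $\mu$, (4.1) shows that $\operatorname{Re}(a\bar b)/\rho$ is constant. So $J_{\mu_*}=\rho$. At vacuum, $J_{\mu_*+t}(1)=-t|B_{\mu_*+t}(1)|^2$. The zeros of $\mu\mapsto B_\mu(1)$ are isolated, so we can choose $t$ to make this negative. Now take $\delta$ small and use continuity in $\mu$. ∎

Return to the solution of (2.1). Its speed may exceed $1$, so we define its state by $\zeta=\min(\ell,0)+i\theta$. Put
$$\tilde\ell=\tfrac12\log(1-h),\qquad \mathcal D=(\ell-\tilde\ell)\Delta\phi .$$
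Since $\varepsilon\Delta\phi=\Lambda=e^{2\ell}-e^{2\tilde\ell}$ and $q\le C_0$, we have $\mathcal D\ge c\Lambda^2/\varepsilon$.

**Proposition 4.3.** *We have $\int_{\Omega_R}\mathcal D\le C$, and hence $\int\Lambda^2\le C\varepsilon$. For each $\mu\ge0$ there is a field $\tilde Q_\mu$ such that*
$$|\tilde Q_\mu-Q_\mu(\zeta)|\le C_\mu|\Lambda|^{1/2},\qquad \int\eta\,|\operatorname{div}\tilde Q_\mu|\le C_\mu\int\eta\,\mathcal D+C_{\mu,\eta}\sqrt\varepsilon .\tag{4.3}$$
*Here $\eta\equiv1$, or $\eta$ is a fixed nonnegative function in $C_c^\infty(\Omega)$.*

*Proof.* Irrotationality and the equation for $h$ give
$$\Delta\phi=D\ell+u^\perp\!\cdot\nabla\theta,\qquad D\theta=u^\perp\!\cdot\nabla\ell,\qquad D\tilde\ell=\Delta\phi/M^2(\tilde\ell).\tag{4.4}$$

*Step 1: dissipation.* Let $g(h)=(\rho\sigma)(\tilde\ell)-1-\tilde\ell$. This function extends continuously to $0\le h\le1$. Using $(\rho\sigma)'=1-M^2\rho\sigma$ and (4.4), we find
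$$\operatorname{div}\tilde Q_*=\mathcal D,\qquad \tilde Q_*=(\ell+g(h))u+\theta u^\perp .\tag{4.5}$$
Integrate this outside a curve $\Gamma$ parallel to $\partial\mathcal O$, and let $\Gamma\to\partial\mathcal O$. The flux of the first term tends to zero, because $u\cdot n\to0$ uniformly. The flux of the second is bounded by (3.1). So $\int\mathcal D\le C$.

*Step 2: gradient estimates.* For $f\in W^{1,4}$, integration by parts gives
$$\int f\big(|\nabla u|^2-(\Delta\phi)^2\big)=\int\nabla f\cdot\big(u\Delta\phi-\tfrac12\nabla q^2\big)+\int_{\partial\mathcal O}f\kappa q^2,\tag{4.6}$$
where $\kappa$ is the signed curvature. Taking $f=1$ gives $\varepsilon\int|\nabla u|^2\le C$. Taking $f=\eta$ then gives
$$\varepsilon\int\eta|\nabla u|^2\le C\int\eta\mathcal D+C_\eta\sqrt\varepsilon .\tag{4.7}$$

We need a stronger estimate near vacuum. Put $h_0=1-q^2=h-\Lambda$, and fix $\alpha$ with $\frac12<\alpha<\min(\beta,1)$. This is the only place where $\gamma<3$ is used. Define $\chi$ by
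$$\chi''(s)=(s^2+\delta^2)^{\alpha-1},\qquad \chi(0)=\chi'(0)=0 .$$
On bounded intervals, $\chi$ and $s\chi'(s)$ are Lipschitz uniformly in $\delta\in(0,1)$. So $Z=\chi(h_0)+\Lambda\chi'(h_0)-\chi(h)$ is $O(|\Lambda|)$, and
$$\operatorname{div}(Zu)=\Lambda D\chi'(h_0)+\big(\chi'(h_0)-\chi'(h)\big)Dh+Z\Delta\phi=\Lambda D\chi'(h_0)+O(\mathcal D).$$
Therefore $|\int\eta\Lambda D\chi'(h_0)|\le C\int\eta\mathcal D+C_\eta\sqrt\varepsilon$. Take $f=\varepsilon\eta\chi'(h_0)$ in (4.6), use (4.7), and let $\delta\to0$. We obtain
$$\varepsilon\int\eta\,|h_0|^{2\alpha-2}|\nabla q|^2\le C\int\eta\mathcal D+C_\eta\sqrt\varepsilon .\tag{4.8}$$
The region $q\le\frac12$ is covered directly by (4.7), and $\nabla q=0$ a.e. on $\{h_0=0\}$.

*Step 3: the other entropies.* Extend $(a,b)=(a_\mu,b_\mu)$ to $\ell>0$ by $a'=\mu b$, $b'=\mu a$. Then $\omega:=\mu b-a'$ equals $M^2(a+\mu b)$ for $\ell<0$ and vanishes for $\ell>0$. Set
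$$\hat a=a(\tilde\ell)+\mu\int_{\tilde\ell}^\ell b=a(\ell)+\int_{\tilde\ell}^\ell\omega,\qquad \tilde Q_\mu=e^{i\mu\theta}\big(i\hat a\,u+b(\ell)u^\perp\big).$$
By Lemma 4.1, $|\omega|\le Cq^2(1-q^2)^{\alpha-1}$ for $q<1$. Hence
$$\Big|\int_{\tilde\ell}^\ell\omega\Big|\le C\,|h^\alpha-(h_0)_+^\alpha|\le C\min\big(|\Lambda|^\alpha,\ |\Lambda||h_0|^{\alpha-1}\big).$$
Together with $(q-1)_+\le|\Lambda|$, this proves the first bound in (4.3).

By (4.4), $D\hat a=\mu b(\ell)D\ell-(a+\mu b)(\tilde\ell)\Delta\phi$. Consequently
$$e^{-i\mu\theta}\operatorname{div}\tilde Q_\mu=i\mu\,\Delta\phi\int_{\tilde\ell}^\ell(b+b')-\mu\,D\theta\int_{\tilde\ell}^\ell\omega .$$
The first term is $O(\mathcal D)$. Since $|D\theta|\le|\nabla q|$, the second is at most $C\Lambda^2/\varepsilon+C\varepsilon|h_0|^{2\alpha-2}|\nabla q|^2$. Apply (4.8). ∎

## 5. Reduction of Young measures

We have no bound on $\theta$, so we compactify it. Let $\Sigma$ be the compact metrizable group of characters of the discrete group $\mathbb Q$, written $\mu\mapsto e^{i\mu\theta}$. It contains $\mathbb R$ as a subgroup. Let $\mathcal S$ be the space of pairs $(q,\theta)\in[0,1]\times\Sigma$, with $\{q=0\}$ collapsed to a point. Then $\mathcal X\subset\mathcal S$, and $Q_\mu$ is continuous on $\mathcal S$ for rational $\mu\ge0$.

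Write $\langle\cdot\rangle$ for integration against a measure $\nu$.

**Theorem 5.1.** *Let $\gamma>1$. Suppose a probability measure $\nu$ on $\mathcal S$ satisfies*
$$\langle Q\times Q'\rangle=\langle Q\rangle\times\langle Q'\rangle\tag{5.1}$$
*for all $Q,Q'\in\{Q_\mu,\overline{Q_\mu}:\mu\in\mathbb Q,\ \mu\ge0\}$. Then $\nu$ is a Dirac mass.*

### 5.1. Exponential moments

Let $\zeta_\infty=\ell_\infty=\log q_\infty$. We treat two kinds of bilinear form together. The first, for a finite measure $\nu$ on $\mathcal X$, is
$$\mathcal B(Q,Q')=\langle Q\times Q'\rangle-\langle Q\rangle\times\langle Q'\rangle .$$
The second, needed in §6, is
$$\begin{aligned}\mathcal B(Q,Q')={}&\big\langle(Q-Q(\zeta_\infty))\times(Q'-Q'(\zeta_\infty))\big\rangle\\&+\int_{S^1}(\partial_eQ\times\partial_eQ')(\zeta_\infty)\,d\varpi(e)+m_\infty(Q\times Q')(\zeta_\infty).\end{aligned}\tag{5.2}$$
In (5.2), $\nu$ is a positive measure on $\mathcal X\setminus\{\zeta_\infty\}$ that integrates $\min(1,|\zeta-\zeta_\infty|^2)$, $\varpi$ is a finite positive measure, and $m_\infty\ge0$.

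**Lemma 5.2.** *Suppose $\mathcal B$ vanishes on $\{Q_\mu,\overline{Q_\mu}:\mu\ge0\}$. Then $e^{s|\zeta|}$ is $\nu$-integrable at infinity for every $s$. Moreover, $\mathcal B$ vanishes on $\{Q_\mu,\overline{Q_\mu}:\mu\in\mathbb C,\ \mu\neq-1,-2,\dots\}$.*

*Proof.* Let $T_0=|\zeta_\infty|+1$, and let $\|\cdot\|_p$ refer to the finite measure $\nu|_{\{|\zeta|>T_0\}}$. Let $[Q]$ be the supremum of $|Q|$ on $\{|\zeta|\le T_0\}$ plus its $C^1$ norm on a small ball about $\zeta_\infty$. Both forms are continuous in the norm $[Q]+\|Q\|_2$. For both, $\mathcal B(Q,\bar Q)=0$ implies
$$\Big|\int_{|\zeta|>T_0}Q\times\bar Q\,d\nu\Big|\le C([Q]+\|Q\|_1)^2.\tag{5.3}$$

Let $\mathcal C$ be the set of $\mu$ for which $G=q|e^{\mu\zeta}|$ lies in $L^2$. It is convex, contains $0$, and is stable under adding positive numbers. In its interior $\mathcal C^\circ$, away from the negative integers, $Q_\mu$ is holomorphic in the above norm.

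*Claim.* For each $\mu_*\in i\mathbb R$ there is $r>0$ with the following property. Suppose $\mu\in\mathcal C$, $|\mu-\mu_*|<r$, and $\mathcal B$ vanishes on the entropies with indices in $\mu+[0,\infty)$ and their conjugates. Then $\mathcal C$ contains the open disc of radius $r$ about $\mu$.

To prove this, take $t,\delta$ from Lemma 4.2. Let $\Delta_\tau$ be the forward difference quotient in $\mu$ with step $\tau>0$. Put $Z=(e^{\tau\zeta}-1)/\tau$, so that $|Z|\le\min(|\zeta|,2/\tau)$. Then
$$\Delta_\tau^mQ_\mu=e^{\mu\zeta}(Z+e^{\tau\zeta}\Delta_\tau)^mH_\mu .$$
When $m\tau$ is small, Cauchy's estimates give $|\Delta^j_\tau H_\mu|\le Cq\,j!\,r_0^{-j}$ for $j\le m$, with $r_0>0$ uniform near $\mu_*$. Expand the power and distinguish $|Z|\ge Km$ from $|Z|<Km$. For large $K$ this gives
$$|\Delta_\tau^mQ_\mu-Z^mQ_\mu|\le CG\sum_{j=1}^m|Z|^{m-j}(m/r_0)^j\le CG\big(K^{-1}|Z|^m+(Km)^m\big).$$
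Also $[\Delta^m_\tau Q_\mu]\le C(Km)^m$. The same bounds hold for $Q_{\mu+t}$.

Put $P=\Delta^m_\tau Q_\mu$ and $P'=\Delta^m_\tau Q_{\mu+t}$. By (4.2) we can fix $K$, depending only on $\mu_*$, so that
$$\tfrac1{2i}\big(P\times\bar P-\delta P'\times\overline{P'}\big)\ge cG^2|Z|^{2m}-CG^2(Km)^{2m}.$$
Integrating and using (5.3), we get the reverse Hölder inequality
$$\|GZ^m\|_2\le C\|GZ^m\|_1+C(Km)^m,$$
with $C$ independent of $m$ and $\tau$. On the other hand,
$$\|GZ^m\|_1\le T^m\|G\|_1+\nu(|\zeta|>T)^{1/2}\|GZ^m\|_2 .$$
Fix $T$ large, absorb the last term, and let $\tau\to0$. This yields $\|G\zeta^m\|_2\le C(Km)^m$ for all $m$. Hence $Ge^{r|\zeta|}\in L^2$ for $r<1/(eK)$, which proves the claim.

The claim at $\mu=\mu_*=0$ shows that $0\in\mathcal C^\circ$. By analytic continuation, $\mathcal B$ then vanishes for all admissible indices in $\mathcal C^\circ$. The claim now shows that $\mathcal C^\circ\cap i\mathbb R$ is closed in $i\mathbb R$, so $i\mathbb R\subset\mathcal C^\circ$. In particular, all exponential moments are finite on each set $\{q\ge q_1\}$ with $q_1>0$.

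Finally let $\mu_*\in i+\mathbb R$. For $\mu$ near $\mu_*$ we have $J_\mu\ge\frac12$ on some interval $[0,q_1]$. The proof of the claim applies with $\delta=0$, because the additional error satisfies $\|G\zeta^m\mathbf 1_{q\ge q_1}\|_2\le C\,m!$. So $i+\mathbb R\subset\mathcal C^\circ$. By convexity, $\mathcal C=\mathbb C$. ∎

### 5.2. Entropies that grow towards stagnation

Lemma 5.2 makes exponentially growing entropies available, as in the arguments of DiPerna [9] and Morawetz [14]. Put
$$dt=\rho\,d\ell,\qquad k=|M^2-1|^{1/2}/\rho ,$$
and denote the sonic values by $\ell_c,t_c$. A computation gives
$$\big((M^2-1)/\rho^2\big)'=(2+1/\beta)M^4/\rho^2>0.\tag{5.4}$$
So $k$ increases with the distance $s=|t-t_c|$ on either side of $t_c$. On either side, the solution of
$$\xi_s=\lambda(k^2-\xi^2),\qquad \xi(0)=0,\qquad \lambda>0,\tag{5.5}$$
is therefore increasing and satisfies $0\le\xi\le k$. It tends to $k$ as $\lambda\to\infty$, since otherwise $\xi_s\ge c\lambda$ on a fixed interval.

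For non-integer $n>0$, let $(a,b)$ solve (4.1) with $\mu=n$ and $(a,b)(\ell_c)=(0,1)$. Put
$$P_n=e^{in\theta}(iau+bu^\perp).$$
This is a linear combination of $Q_n$ and $\overline{Q_{-n}}$.

For $\ell\le\ell_c$, the ratio $-a/(\rho b)$ solves (5.5) with $\lambda=n$. Writing $x_n=-a/b$, we get
$$P_n=be^{in\theta}(u^\perp-ix_nu),\qquad b'=-nx_nb,\qquad \tfrac i2P_n\times\overline{P_n}=q^2b^2x_n .\tag{5.6}$$
Here $x_n\to\sqrt{1-M^2}$, uniformly on $\ell\le\ell_c$ because $x_n/\rho$ is monotone.

For $\ell>\ell_c$, the quantity $b^2+(a/\rho k)^2$ is decreasing by (5.4). Thus $|b|\le1$, and (4.1) gives $|a|\le n\rho\int_{\ell_c}^\ell M^2/\rho\le n$. We conclude:

**(G)** If $\ell_2<\ell_1<\ell_c$, then $P_n/b(\ell_2)$ tends to zero exponentially fast, uniformly on $\{\ell\ge\ell_1\}$.

### 5.3. Proof of Theorem 5.1

**Step 0: reduction to real angles.** Let $L\to\infty$ through the factorials. For $\theta\in\Sigma$, choose $\theta_L\in(-\pi L,\pi L]$ with $e^{i\theta_L/L}=e^{i\theta/L}$. These numbers are compatible modulo $2\pi L$. So either $\theta\in\mathbb R$, or $|\theta_L|\to\infty$. For $f\in C^1[0,\mu_1]$, summation by parts then gives
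$$\frac1L\sum_{0\le j\le\mu_1L}f(j/L)e^{ij\theta/L}\longrightarrow\mathbf 1_{\theta\in\mathbb R}\int_0^{\mu_1}f(\mu)e^{i\mu\theta}d\mu .\tag{5.7}$$

Call the sets $(0,1]\times(\theta_0+\mathbb R)$ *leaves*. Suppose every leaf is $\nu$-null. By (5.7) and dominated convergence for $\nu\otimes\nu$,
$$\frac1L\sum_{0\le j\le\mu_1L}|\langle Q_{j/L}\rangle|^2\to0\quad\text{for every }\mu_1 .$$
But (4.2) and (5.1) give $c\langle q^3\rangle\le|\langle Q_\mu\rangle|^2+|\langle Q_{\mu+t}\rangle|^2$ for all small rational $\mu\ge0$. So $\nu$ is the Dirac mass at $q=0$.

Otherwise some leaf has positive mass. Choose its representative $\theta_0$ with $e^{i\theta_0}=1$. Translation by $\theta_0$ multiplies each $Q_\mu$ by a constant, so we may assume the leaf is $\mathcal X$. For $f\in C_c^\infty(0,\infty)$ put
$$Q_f=\int f(\mu)Q_\mu\,d\mu .$$
By (5.7), the Riemann sums converge boundedly to $\mathbf 1_{\mathcal X}Q_f$. Hence $\nu|_{\mathcal X}$ satisfies (5.1) for these entropies. Letting $f$ tend to a point mass gives (5.1) for all real $\mu\ge0$.

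Replace $\nu$ by $\nu|_{\mathcal X}$, a nonzero measure of mass at most one. Lemma 5.2 applies to it. It suffices to show that it is a Dirac mass of mass one.

**Step 1: $\nu$ charges the subsonic region.** Let $\ell_0=\operatorname{ess\,inf}\ell\in[-\infty,\ell_c)$, and normalize $\|P_n\|_{L^2(\nu)}=1$. By (G), $P_n\to0$ uniformly on $\{\ell\ge\ell_1\}$ for each $\ell_1>\ell_0$. Then (5.6) and (5.1) give $|\langle P_n\rangle|\ge c$ for large $n$. By Cauchy–Schwarz, $\nu(\ell<\ell_1)\ge c^2$ for all $\ell_1>\ell_0$. So $\ell_0$ is finite and $\nu_0=\nu|_{\{\ell=\ell_0\}}$ is nonzero.

Now normalize instead by $b(\ell_0)=1$. Then $P_n\to0$ boundedly on $\{\ell>\ell_0\}$. Average (5.1) for $P_n,\overline{P_n}$ over $n\in[\kappa,2\kappa]$ and let $\kappa\to\infty$. The average of $e^{in(\theta-\theta')}$ tends to $\mathbf 1_{\theta=\theta'}$, so (5.6) gives
$$\nu_0(\mathcal X)=\sum_\zeta\nu_0(\{\zeta\})^2 .$$
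This forces $\nu_0$ to be a single atom of mass one.

**Step 2: $\nu$ is carried by $\{\ell\ge\ell_c\}$ and $\langle\rho q^2\rangle>0$.** For $\lambda>0$, each real solution of $y_t=\lambda x$, $x_t=\lambda k^2y$ gives the entropies
$$e^{\pm\lambda\theta}(yu^\perp\mp x\rho u).$$
They are combinations of the real and imaginary parts of $Q_{\mp i\lambda}$, which are independent because $J_{\mp i\lambda}=\rho$. We use two families:
$$U_\lambda=Y(u^\perp-\xi\rho u),\quad Y=ye^{\lambda\theta};\qquad\qquad \tilde U_\lambda=\tilde Y(u^\perp-\tilde\xi\rho u),\quad\tilde Y=\tilde ye^{-\lambda\theta}.$$

For the first, take $(x,y)(t_c)=(0,1)$. Then $\xi=x/y$ solves (5.5).

For the second, let $\tau$ be the $t$-distance to vacuum. Solve
$$\tilde y_{\tau\tau}=\lambda^2k^2\tilde y,\qquad \tilde y(0)=0,\quad \tilde y_\tau(0)=\lambda,\qquad\text{and put}\quad\tilde\xi=\tilde y_\tau/(\lambda\tilde y).$$
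This is solvable because $\int_0^\tau k^2\tau'\,d\tau'=O(\tau^{1/(\beta+1)})$. The entropy $\tilde U_\lambda$ vanishes at vacuum.

We claim that, for $\lambda\ge1$,
$$\tilde\xi>k,\qquad v:=-\partial_\lambda\tilde\xi\ge c\lambda^{-4\beta-4}.\tag{5.8}$$
The function $\mathcal E=\tilde y^2(\tilde\xi^2-k^2)$ satisfies $\mathcal E(0)=1$. By (5.4), $\mathcal E_\tau=-(k^2)_\tau\tilde y^2\ge c\tilde y^2$. Hence $\tilde\xi>k$, and $\tilde\xi_\tau=\lambda(k^2-\tilde\xi^2)<0$. Differentiating this equation in $\lambda$ gives $(\tilde y^2v)_\tau=\mathcal E$. Therefore
$$\tilde y^2v\ge\tau+c\int_0^\tau(\tau-\tau')\tilde y(\tau')^2d\tau' .$$
Let $\tau_\lambda=c_1\lambda^{-2\beta-2}$ with $c_1$ small. On $(0,\tau_\lambda]$ we have $\lambda\le\tilde y_\tau\le2\lambda$, so $v\ge c\lambda^{-2}$ there. For $\tau\ge\tau_\lambda/2$, monotonicity of $\tilde\xi$ gives $\tilde y_\tau/\tilde y\le4/\tau_\lambda$. So for $\tau\ge\tau_\lambda$, the integral over $[\tau-\tau_\lambda/2,\tau]$ gives $v\ge c\tau_\lambda^2$. This proves (5.8).

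Let $\mathbb E[f]=\langle f\rho q^2\rangle/\langle\rho q^2\rangle$, a probability on the non-vacuum states. By (5.1), $\langle\rho u\rangle\times\langle u^\perp\rangle=\langle\rho q^2\rangle>0$. Pairing our entropies with $\rho u$ shows that
$$\langle U_\lambda\rangle=\mathbb E[Y]\big(\langle u^\perp\rangle-s_\lambda\langle\rho u\rangle\big),\qquad\langle\tilde U_\lambda\rangle=\mathbb E[\tilde Y]\big(\langle u^\perp\rangle-\tilde s_\lambda\langle\rho u\rangle\big)$$
for some real numbers $s_\lambda,\tilde s_\lambda$. Pairing them with each other gives
$$\tilde s_{\lambda'}-s_\lambda=\frac{\mathbb E[Y_\lambda\tilde Y_{\lambda'}(\tilde\xi_{\lambda'}-\xi_\lambda)]}{\mathbb E[Y_\lambda]\,\mathbb E[\tilde Y_{\lambda'}]}\ge0,\qquad\tilde s_\lambda-\tilde s_{\lambda'}=\frac{\mathbb E[\tilde Y_\lambda\tilde Y_{\lambda'}(\tilde\xi_\lambda-\tilde\xi_{\lambda'})]}{\mathbb E[\tilde Y_\lambda]\,\mathbb E[\tilde Y_{\lambda'}]} .$$
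The second identity, (5.8) and Cauchy–Schwarz give $-d\tilde s_\lambda/d\lambda\ge c\lambda^{-4\beta-4}$. Since $\tilde s_{\lambda+1}\ge s_\lambda$, it follows that $\tilde s_\lambda-s_\lambda\ge c\lambda^{-4\beta-4}$.

The Wronskian $\mathcal W=y\tilde y(\tilde\xi+\xi)$ is independent of $t$. So the first identity with $\lambda'=\lambda$ yields
$$\mathbb E[Y]\,\mathbb E[\tilde Y]\le C\lambda^{4\beta+4}\,\mathcal W.\tag{5.9}$$
Let $z_\pm=\theta\pm\int_{t_c}^tk$ be the Riemann invariants. We have $\lambda^{-1}\log y\to\int_{t_c}^tk$ and $\tilde\xi_\lambda+\xi_\lambda\le2\tilde\xi_1$. So for any two non-vacuum states,
$$\frac{Y(\zeta_1)\tilde Y(\zeta_2)}{\mathcal W}=\frac{e^{\lambda(\theta_1-\theta_2)}y(t_1)}{y(t_2)\,(\tilde\xi+\xi)(t_2)}\ge\exp\big(\lambda[z_+(\zeta_1)-z_+(\zeta_2)-o(1)]\big).$$
By (5.9) and Fatou's lemma, $z_+$ is constant $\mathbb E$-almost surely. Reversing the sign of $\theta$ shows the same for $z_-$.

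Thus the non-vacuum part of $\nu$ is one atom, of mass $m>0$. The entropies $\tilde U_\lambda$ and $\rho u$ vanish at vacuum and are independent at the atom. So (5.1) gives $m=m^2$, and $m=1$.

**Step 3: $\nu$ is carried by the vacuum $\{\ell=0\}$.** There $Q_\mu=B_\mu(1)S[e^{i\mu\theta}]$, where $S[f]=fu^\perp-f_\theta u$. These are the entropies of the eikonal equation [8], and $S[f]\times S[g]=fg_\theta-f_\theta g$.

Differentiating at $\mu=0$ shows that (5.1) holds for $S[\theta^j]$. With $v_j=\langle S[\theta^j]\rangle$ and $m_j=\langle\theta^j\rangle$, it reads $v_j\times v_l=(l-j)m_{j+l-1}$. The Plücker identity for the four plane vectors $v_0,\dots,v_3$ becomes
$$0=m_0m_4-4m_1m_3+3m_2^2=\tfrac12\iint(\theta-\theta')^4\,d\nu\,d\nu .$$
So $\nu$ is one atom. The relation for $S[1]$ and $S[\theta]$ gives $m_0=m_0^2$. ∎

## 6. A coercive null Lagrangian

For a positive integer $L$, put $w=e^{\zeta/L}$. This is an $L$-th root of $u_1+iu_2$. The entropies $Q_{j/L}$, $j\ge0$, are continuous functions of $w$ on the closed unit disc, and are smooth for $0<|w|<1$. Let $w_\infty=q_\infty^{1/L}$.

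**Proposition 6.1.** *There are an integer $L$, a finite list $\mathbf Q=(Q^1,\dots,Q^I)$ of real linear combinations of the $\operatorname{Re}Q_{j/L}$ and $\operatorname{Im}Q_{j/L}$, and a quadratic form $N(Y)=\sum c_{il}\,Y^i\times Y^l$, such that*
$$N\big(\mathbf Q(w)-\mathbf Q(w_0)\big)\ge|w-w_0|^2$$
*for all $|w|\le1$ and all $w_0$ near $w_\infty$.*

*Proof.* We first use the real and imaginary parts of the $Q_f$, $f\in C_c^\infty(0,\infty)$. They are $O(q(1+|\theta|)^{-2})$ on $\mathcal X$.

Compactify $\mathcal X\setminus\{\zeta_\infty\}$ by a point at infinity and by the circle of directions at $\zeta_\infty$. The functions
$$\frac{(Q-Q(\zeta_\infty))\times(Q'-Q'(\zeta_\infty))}{\min(1,|\zeta-\zeta_\infty|^2)}$$
are continuous on this compact space. We claim that some linear combination of them is strictly positive.

If not, the Hahn–Banach theorem gives a nonzero positive measure annihilating all of them. This is a form (5.2), with $(\nu,\varpi,m_\infty)\ne0$, that vanishes on the $Q_f$ and their conjugates. By dominated convergence it satisfies the hypothesis of Lemma 5.2. Hence $\mathcal B(P_n,\overline{P_n})=0$ for all non-integer $n>0$.

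Suppose $\nu(\ell<\ell_1)>0$ for some $\ell_1<\ell_\infty$. Normalize $P_n$ in $L^2(\nu|_{\{\ell<\ell_1\}})$. By (G) and (4.1), $P_n\to0$ uniformly on $\{\ell\ge\ell_1\}$ and in $C^1$ near $\zeta_\infty$. Then (5.6) gives $\frac i2\mathcal B(P_n,\overline{P_n})\ge c-o(1)$, a contradiction. So $\nu$ is carried by $\{\ell\ge\ell_\infty\}$.

Now normalize by $b(\ell_\infty)=1$, and put
$$\Pi_\kappa(\zeta)=\frac1\kappa\int_\kappa^{2\kappa}\tfrac i2\big(P_n(\zeta)-P_n(\zeta_\infty)\big)\times\overline{\big(P_n(\zeta)-P_n(\zeta_\infty)\big)}\,dn .$$
Let $x_0=\sqrt{1-M^2(q_\infty)}>0$. We examine two regimes as $\kappa\to\infty$.

* By (5.6) and (4.1),
$$P_{s\kappa}(\zeta_\infty+z/\kappa)\to e^{s(-x_0\operatorname{Re}z+i\operatorname{Im}z)}(u_\infty^\perp-ix_0u_\infty)$$
in $C^1_{\rm loc}$, uniformly for $s\in[1,2]$. So on each bounded set of $z$ we have $\Pi_\kappa(\zeta_\infty+z/\kappa)\ge c|z|^2$ for large $\kappa$.
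* Suppose $\ell\ge\ell_\infty$ and $\kappa|\zeta-\zeta_\infty|\to\infty$. Then the average of $P_n(\zeta)$ tends to zero. This follows from decay if $\kappa(\ell-\ell_\infty)\to\infty$, and from the oscillation of $e^{in\theta}$ if $\kappa(\ell-\ell_\infty)$ stays bounded. Also $\frac i2P_n\times\overline{P_n}\ge-o(1)$, by (5.6) and (G). Hence $\liminf\Pi_\kappa(\zeta)\ge q_\infty^2x_0$.

Thus, for large $\kappa$, the average of $\frac i2\mathcal B(P_n,\overline{P_n})$ has strictly positive integrands in all three terms of (5.2). This contradiction proves the claim.

By Poisson summation,
$$\frac1L\sum_jf(j/L)Q_{j/L}(\zeta)=\sum_{l\in\mathbb Z}Q_f(\zeta+2\pi iLl).$$
As $L\to\infty$, the difference between this sum and $Q_f$ tends to zero uniformly on $|\theta|\le\pi L$, and in $C^1$ near $\zeta_\infty$. So for large $L$ the inequality holds with $w_0=w_\infty$, after multiplying $N$ by a constant.

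The entropies are uniformly continuous on the disc and $C^1$ near $w_\infty$. After doubling $N$, the inequality therefore persists for $w_0$ near $w_\infty$. ∎

The next lemma is a form of Bojarski's higher integrability argument; see [2]. For $Y:\mathbb T\to(\mathbb R^2)^I$, write $Y=\bar Y+V+W$. Here $\bar Y$ is the mean, $V$ is divergence free with mean zero, and $W=\nabla\Delta^{-1}\operatorname{div}Y$.

**Lemma 6.2.** *Suppose $Y$ is bounded and $N(Y)\ge c|Y|^2-E^2$ pointwise. For all $p>2$ close enough to $2$, with constants independent of the size of $\mathbb T$,*
$$\|Y\|_p\le C\big(\|\bar Y\|_p+\|W\|_p+\|E\|_p\big).$$

*Proof.* Write $N(V)=\mathcal AV\cdot V$, where $(\mathcal AV)^l=\sum_ic_{il}(V^i)^\perp$. For a small fixed $s>0$, the hypothesis gives
$$|V-s\mathcal AV|\le k_0|V|+C(|\bar Y|+|W|+|E|),\qquad k_0<1 .$$
Each component of $\mathcal AV$ is a gradient. So $V=\mathbb P(V-s\mathcal AV)$, where $\mathbb P$ projects onto divergence-free fields of mean zero. By the Riesz–Thorin theorem, $k_0\|\mathbb P\|_{L^p\to L^p}<1$ for $p$ near $2$. ∎

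Fix such a $p$ with $p\le8/3$, and put $\vartheta=2-4/p\le\frac12$. We will use the standard scale-invariant bounds
$$\|\nabla\Delta^{-1}f\|_{L^{2,\infty}}\le C\|f\|_1,\qquad\|W\|_4\le C\|Y\|_4,\qquad\|g\|_p\le C\|g\|_{L^{2,\infty}}^{1-\vartheta}\|g\|_4^\vartheta .\tag{6.1}$$
The first also holds for measures $f$.

## 7. Proof of Theorem 1

Take $R_j\to\infty$ and $\varepsilon_j=R_j^{-6}$, and let $(\phi_j,h_j)$ be the solutions from Proposition 2.1. We pass to subsequences freely.

### 7.1. Convergence and the equation

By Proposition 4.3 and the div–curl lemma, the Young measure of the maps $\zeta_j$, with values in $\mathcal S$, satisfies (5.1) at almost every point of $\Omega$. By Theorem 5.1, a subsequence converges a.e. to a map $\zeta:\Omega\to\mathcal S$.

Since $\Lambda_j\to0$ in $L^2$, we get
$$u_j\to u=\nabla\phi,\qquad |u|\le1,\qquad h_j\to1-|u|^2,$$
boundedly and almost everywhere. Passing to the limit in $\int h_j^\beta u_j\cdot\nabla\eta=0$ proves (1).

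Let $\mathfrak m$ be the weak limit of the measures $\mathcal D_j\,dx$ in $\Omega$. By (4.3), $|\operatorname{div}Q_\mu(\zeta)|\le C_\mu\mathfrak m$ for rational $\mu\ge0$.

### 7.2. The entropy condition

Choose any positively oriented orthonormal frame $e_1,e_2$. Let $K\subset\Omega$ be a closed rhombus with diagonals along $e_1$ and $e_2$. Orient its upper and lower halves from left to right. Let $S$ be the open sector of vectors that have positive scalar product with both side directions. Put
$$\Theta(u)=\arcsin(u\cdot e_2/q),\qquad Q_\Theta=(\rho\sigma-1)u+\Theta u^\perp .$$
The field $Q_\Theta$ is a continuous function of $u$. We claim that for almost every translate of $K$,
$$0\le\mathfrak m(K^\circ)\le\int_{\partial K}\Big(Q_\Theta(u)\cdot n+6\pi\,\mathbf 1_{u\notin S}\,|u^\perp\!\cdot n|\Big)ds .\tag{7.1}$$

Consider first a viscous solution. It has no critical points in $K$. So for almost every $t$, the set $K\cap\{\phi=t\}$ is a finite union of arcs as in Lemma 3.1. Orient them by $u^\perp$. By the area formula, $\int_{\partial K}(\theta-\Theta)u^\perp\cdot n\,ds$ is the integral in $t$ of the sum of the increments of $\theta-\Theta$ along these arcs. Each increment is at most $3\pi$ in absolute value.

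Call an endpoint *bad* if $u\notin S$ there. On each half of $\partial K$, upward and downward crossings of the level $t$ alternate, and downward crossings are bad. So if there are $B$ bad endpoints, there are at most $1+B$ arcs.

If $B=0$, the only possible arc runs from the lower half to the upper half. Its chord and its end tangents all have positive $e_2$-component. By Lemma 3.1, its increment is zero. If $B\ge1$, the increments sum to at most $6\pi B$. Therefore
$$\Big|\int_{\partial K}(\theta-\Theta)u^\perp\!\cdot n\,ds\Big|\le6\pi\int_{\partial K}\mathbf 1_{u\notin S}\,|u^\perp\!\cdot n|\,ds .$$
Combine this with (4.5) and let $j\to\infty$. For almost every translate the fields converge a.e. on $\partial K$, and the last integrand is upper semicontinuous in $u$. This proves (7.1).

*Sectors.* Suppose $u$ takes values in a closed sector of opening less than $\pi$ on an open set. Take $e_1$ along its axis, and take $K$ so thin that $S$ contains all nonzero vectors of the sector. The error term in (7.1) then vanishes. Also $Q_\Theta-Q_*$ is a constant multiple of the divergence-free field $u^\perp$. So $(\operatorname{div}Q_*)*\mathbf 1_K\ge0$, and shrinking $K$ gives $\operatorname{div}Q_*\ge0$.

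*Jumps.* The blow-up at a jump point is a weak solution. Choose the frame and the labels $\pm$ so that $n=e_2$ and
$$u^\pm=(v,s_\pm),\qquad v\ge0,\qquad \rho_+s_+=\rho_-s_-=m .$$
Nonnegativity of the right side of (7.1) passes to the blow-up. Apply it to the rhombus with vertices $\pm e_1,\pm\delta e_2$. The error term is zero for small $\delta$ if $v>0$, and is $O(\delta)$ if $v=0$. Hence, with $q^2=v^2+s^2$,
$$0\le\big(Q_\Theta(u^+)-Q_\Theta(u^-)\big)\cdot e_2=\int_{s_-}^{s_+}\frac{s\,(m-\rho s)}{\rho q^2}\,ds .$$
The integrand is negative almost everywhere between $s_-$ and $s_+$. This is clear if $m=0$. If $m\neq0$, then $s$ has the sign of $m$, and $|s|\rho>|m|$ by strict log-concavity of $|s|\rho$. Thus $s_+<s_-$, which completes the proof of (2).

### 7.3. Integrability at infinity

Fix a smooth function $\eta_0$ that vanishes near $\overline{\mathcal O}$ and equals $1$ outside a ball $B_0$. Put $E_j=|\Lambda_j|^{1/2}+\mathbf 1_{B_0}$. Since $\int\Lambda_j^2\le CR_j^{-6}$, the functions $E_j$ are bounded in $L^1\cap L^\infty(\mathbb T)$.

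Let $Y$ be $\eta_0$ times a fixed linear combination of constants, the $\tilde Q_\mu$ and their conjugates. Then $Y$ is bounded and $\|\operatorname{div}Y\|_1\le C$. By (6.1), its gradient part satisfies
$$\|W\|_p\le C\big(1+\|Y\|_p^{1/2}\big).\tag{7.2}$$
In particular, the mean of $|W|^2$ over $\mathbb T$ tends to zero. The cross product of two divergence-free fields of mean zero has mean zero. So any weak limit of the distribution of $\zeta_j$ over $\Omega_{R_j}$ satisfies (5.1), and is a Dirac mass.

Its velocity is $u_\infty$, because
$$\int_{\Omega_{R_j}}(u_j-u_\infty)\,dx=\int_{\partial\mathcal O}\phi_{{\rm p},j}\,n\,ds=O(1).\tag{7.3}$$
Take $L,\mathbf Q,N$ from Proposition 6.1, and put $w_j=e^{\zeta_j/L}$ and $d_j=|w_j-w_\infty|$. Set $d_j=0$ in $\mathcal O$. After adding a fixed multiple of $2\pi$ to $\theta_j$, the mean of $d_j^2$ tends to zero.

Now let $Y=\eta_0(\tilde{\mathbf Q}-\mathbf Q(w_\infty))$, where $\tilde{\mathbf Q}$ is formed from the $\tilde Q_\mu$ as $\mathbf Q$ is from the $Q_\mu$. By (4.3), $Y=\mathbf Q(w_j)-\mathbf Q(w_\infty)+O(E_j)$. So
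$$N(Y)\ge c|Y|^2-CE_j^2,\qquad d_j\le C(|Y|+E_j),\qquad |Y|\le C(d_j+E_j).$$
Up to an error $O(d_j^2+E_j)$, the field $Y$ is a linear function of $u_j-u_\infty$. By (7.3) and Hölder's inequality,
$$\|\bar Y\|_p\le CR_j^{2/p-2}\big(\|d_j\|_2^2+1\big)\le o(1)\|d_j\|_p+C .$$
Lemma 6.2 and (7.2) now give $\|d_j\|_p\le C$. Hence the limit $w$ of $w_j$ satisfies $w-w_\infty\in L^p(\Omega)$. The exponent $p$ can be taken arbitrarily close to $2$, and $u$ is bounded. So $u-u_\infty\in L^p(\Omega)$ for all $p>2$.

### 7.4. Regularity at infinity

We prove an excess decay estimate. The properties used are invariant under translation and dilation, so we work on a unit ball $B_1\subset\Omega$. Let $w_0$ be near $w_\infty$, let $u_0$ be its velocity, and suppose that
$$\delta^2=\frac1{|B_1|}\int_{B_1}|w-w_0|^2$$
is small.

Apply (7.1) to squares with $e_1$ along $u_\infty$. The field
$$Q_\Theta(u)-\sigma(|u_0|)\rho u-\Theta(u_0)u^\perp$$
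has zero differential at $u_0$, and has the same flux as $Q_\Theta(u)$. Also $\mathbf 1_{u\notin S}\le C|u-u_0|^2$. Averaging over translates gives $\mathfrak m(B_{1/4})\le C\delta^2$.

Let $\eta\in C_c^\infty(B_{1/4})$ equal $1$ on $B_{1/8}$. Regard $Y=\eta(\mathbf Q(w)-\mathbf Q(w_0))$ as a field on the unit torus. Then $N(Y)\ge c|Y|^2$ and $|\bar Y|\le C\delta$.

The divergence of $Y$ is a measure of mass $O(\delta^2)$ plus a function of $L^2$ norm $O(\delta)$. The function contributes $O(\delta)$ to $W$ in $L^4$. By (6.1), the measure contributes $O(\delta^{2(1-\vartheta)})=O(\delta)$ in $L^p$. Lemma 6.2 therefore gives $\|w-w_0\|_{L^p(B_{1/8})}\le C\delta$. Since $w$ is bounded,
$$\big\||w-w_0|^2\big\|_{L^2(B_{1/8})}\le C\delta^{p/2}.$$

The matrix $\mathsf A=\partial(\rho u)/\partial u$ at $u_0$ is positive definite, because $u_0$ is subsonic. The equation reads $\operatorname{div}(\mathsf A(u-u_0))=\operatorname{div}O(|w-w_0|^2)$. Solving the Dirichlet problem on $B_{1/8}$ gives a function $\varphi$ with
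$$\operatorname{div}(\mathsf A\nabla\varphi)=0,\qquad\|\nabla\varphi\|_2\le C\delta,\qquad\|u-u_0-\nabla\varphi\|_2\le C\delta^{p/2}.$$
Let $w_1$ be the $L$-th root of $u_0+\nabla\varphi(0)$ near $w_0$. Then $|w_1-w_0|\le C\delta$, and
$$|w-w_1|\le C|u-u_0-\nabla\varphi(0)|+C|w-w_0|^2 .$$
Interior estimates for $\varphi$ now yield
$$\Big(\frac1{|B_\tau|}\int_{B_\tau}|w-w_1|^2\Big)^{1/2}\le C\tau\delta+C\tau^{-1}\delta^{p/2}\le\frac\delta2,$$
provided we first fix $\tau$ small and then take $\delta$ small.

By §7.3, $\|w-w_\infty\|_{L^2(B_1(x))}\to0$ as $|x|\to\infty$. So the estimate can be iterated at every distant point, starting from $w_0=w_\infty$. The successive base points stay near $w_\infty$, since their increments are bounded by a geometric series.

By Campanato's criterion, $w$ is Hölder continuous outside a bounded set, and $w(x)\to w_\infty$ as $|x|\to\infty$. In that region (1.1) is uniformly elliptic, and Schauder theory shows that $u$ is smooth. This proves (3) and completes the proof of Theorem 1. ∎

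## References

1. G. Alessandrini, V. Nesi, Univalent σ-harmonic mappings, *Arch. Ration. Mech. Anal.* 158 (2001).
2. K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.
3. L. Bers, Existence and uniqueness of a subsonic flow past a given profile, *Comm. Pure Appl. Math.* 7 (1954).
4. G.-Q. Chen, Morawetz's contributions to the mathematical theory of transonic flows, shock waves, and partial differential equations of mixed type, *Bull. Amer. Math. Soc.* 61 (2024).
5. G.-Q. Chen, C. Dafermos, M. Slemrod, D. Wang, On two-dimensional sonic-subsonic flow, *Comm. Math. Phys.* 271 (2007).
6. G.-Q. Chen, T. Giron, S. Schulz, The Morawetz problem for supersonic flow with cavitation, arXiv:2401.17524.
7. G.-Q. Chen, M. Slemrod, D. Wang, Vanishing viscosity method for transonic flow, *Arch. Ration. Mech. Anal.* 189 (2008).
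8. A. DeSimone, R. Kohn, S. Müller, F. Otto, A compactness result in the gradient theory of phase transitions, *Proc. Roy. Soc. Edinburgh A* 131 (2001).
9. R. DiPerna, Convergence of approximate solutions to conservation laws, *Arch. Ration. Mech. Anal.* 82 (1983).
10. M. Feistauer, J. Nečas, On the solvability of transonic potential flow problems, *Z. Anal. Anwendungen* 4 (1985).
11. I. Gamba, C. Morawetz, A viscous approximation for a 2-D steady semiconductor or transonic gas dynamic flow: existence theorem for potential flow, *Comm. Pure Appl. Math.* 49 (1996).
12. H. Hopf, Über die Drehung der Tangenten und Sehnen ebener Kurven, *Compositio Math.* 2 (1935).
13. C. Morawetz, On the non-existence of continuous transonic flows past profiles I–III, *Comm. Pure Appl. Math.* 9–11 (1956–58).
14. C. Morawetz, On a weak solution for a transonic flow problem, *Comm. Pure Appl. Math.* 38 (1985); On steady transonic flow by compensated compactness, *Methods Appl. Anal.* 2 (1995).
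15. S. Osher, M. Hafez, W. Whitlow, Entropy condition satisfying approximations for the full potential equation of transonic flow, *Math. Comp.* 44 (1985).
16. M. Shiffman, On the existence of subsonic flows of a compressible fluid, *J. Rational Mech. Anal.* 1 (1952).
17. L. Tartar, Compensated compactness and applications to partial differential equations, in *Heriot-Watt Symposium IV*, Pitman, 1979.
18. D. Wang, T.-Y. Wang, W. Wang, Global three-dimensional subsonic Euler flows past an axisymmetric obstacle with large vorticity, arXiv:2602.22598.
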